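\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\esf}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\hh}{\mathcal{H}}
\newcommand{\ptl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Positive curvature without isoperimetric regions]{Positively curved manifolds and convex bodies without isoperimetric regions}
\author{Claude}
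\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$ we construct a complete noncollapsed $n$-manifold, with positive and bounded sectional curvature, that has no isoperimetric region of any volume. We also construct a smooth unbounded convex body in $\rr^n$ with the same property. The volume growth of these examples can be any power $r^\alpha$ with $2\le\alpha<n$, or arbitrarily close to Euclidean. This range is optimal: we show that subquadratic growth forces the existence of isoperimetric regions of large volume, as Euclidean growth was known to do.
\end{abstract}

\subjclass[2020]{49Q20, 53C20, 52A20}
\keywords{Isoperimetric profile, nonnegative sectional curvature, unbounded convex bodies, asymptotic cylinders, volume growth}

\maketitle

\section{Introduction}

This paper is about the existence of sets of least perimeter and given volume in a complete noncompact space $X$ of nonnegative sectional curvature. The main cases are Riemannian manifolds and unbounded convex bodies of Euclidean space, where perimeter is measured in the interior. The \emph{isoperimetric profile} $I_X(v)$ is the infimum of the perimeters of the subsets of volume $v$, and a set attaining it is an \emph{isoperimetric region}. We always assume that $X$ is \emph{noncollapsed}, meaning that the volumes of its unit balls have a positive lower bound. Otherwise the profile vanishes and minimizers trivially fail to exist.

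Existence is known in several situations. Ritor\'e \cite{ri} proved it for all volumes in dimension two, and Mondino and Nardulli \cite{mn} for manifolds that are locally Euclidean at infinity. For large volumes, it holds at both ends of the range of possible volume growths. Ritor\'e and Vernadakis \cite{rv} obtained it for smooth cylindrically bounded convex bodies, and Antonelli and Pozzetta \cite{ap} for all spaces of linear volume growth. The case of Euclidean volume growth is due to Leonardi, Ritor\'e and Vernadakis \cite{lrv} for convex bodies, and to Antonelli, Bru\`e, Fogagnolo and Pozzetta \cite{abfp} for manifolds. In the negative direction, Antonelli and Glaudo \cite{ag} found positively curved manifolds and convex bodies, in every dimension $n\ge3$, without isoperimetric regions of \emph{small} volume. Their examples have Euclidean volume growth, and so they contain isoperimetric regions of all large volumes. These results leave open whether large isoperimetric regions always exist, and even whether a noncollapsed space of nonnegative sectional curvature must contain any isoperimetric region.

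Both questions are answered here in the negative. In Theorem~\ref{thm:main} we construct, for every $n\ge 3$, a complete noncollapsed $n$-manifold with positive and bounded sectional curvature that has \emph{no isoperimetric region of any volume}. The same theorem gives a smooth convex body in $\rr^n$, with positive and bounded principal curvatures, having this property. The volume of balls can be made to grow like $r^\alpha$ for any $\alpha\in[2,n)$, or faster than any given function which is $o(r^n)$. In Theorem~\ref{thm:subquadratic} we extend the existence of large isoperimetric regions from linear growth to growth $o(r^2)$. As a consequence, growth of order $r^\alpha$ guarantees existence for large volumes if and only if $\alpha<2$ or $\alpha=n$. This is Corollary~\ref{cor:exponents}.

Our starting point is the method of \cite{rv}. There, sets going to infinity are compared with sets in the asymptotic cylinder, and large sets are controlled by applying an isoperimetric inequality to their horizontal sections, as in Duzaar and Steffen \cite{ds}. Minimizers exist because escaping to infinity is too expensive. We use the same tools in a space where escaping is always profitable. The idea of an edge that becomes sharper along the end, without reaching its limit, is taken from Antonelli and Glaudo \cite{ag}. To treat all volumes at once, and to keep the curvature bounded, we round the edge and let two parameters vary. The opening angle oscillates, so that all sufficiently narrow rounded cones appear as bases of asymptotic cylinders. This makes the profile $O(\sqrt v)$, and then the slicing estimate of Lemma~\ref{lem:slicing} bounds the volume of a minimizer in terms of its position. The radius of the rounding decreases slowly to $1$. Hence, near any minimizer, the space is almost flat or is close to a strictly enlarged copy of one of its own asymptotic cylinders. Enlarging a cylinder strictly increases its profile by Proposition~\ref{prp:J}, a strict form of \cite[Lemma~4.6]{rv}, and this gives a contradiction. The isoperimetric problem in the cylinders never has to be solved.

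Four sections follow. Section~\ref{sec:prelim} fixes notation and collects general properties of the profile, and Section~\ref{sec:cylinders} deals with the model cylinders. The examples are built in Section~\ref{sec:examples}, and the existence theorem is proved in Section~\ref{sec:subquadratic}.

\section{Preliminaries}
\label{sec:prelim}

By a \emph{space} we mean a complete noncompact $n$-dimensional Alexandrov space $X$ of nonnegative curvature, possibly with boundary. We write $|E|=\hh^n(E)$ for the volume of a subset, $P(E)$ for its perimeter, and $B_X(x,r)$ for metric balls. When we speak of the points or the diameter of $E$, we refer to the support of the restriction of $\hh^n$ to $E$. Our references for finite perimeter sets and for convex sets are \cite{afp} and \cite{sch}. We put
\[
\beta=\frac{n-1}{n}.
\]

\begin{theorem}[\cite{apps1,apps2}; see \cite{lrv} for convex bodies]
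\label{thm:concave}
If $X$ is a noncollapsed space, then $I_X^{1/\beta}$ is positive and concave on $(0,\infty)$. In particular, $I_X$ is continuous and nondecreasing, and $I_X(v)/v^\beta$ is nonincreasing.
\end{theorem}

Diameter bounds like the next one are well known; compare \cite{lrv,apps1}.

\begin{lemma}
\label{lem:diam}
An isoperimetric region $E$ of volume $v$ in a noncollapsed space $X$ satisfies $\diam E\le \La(n)\,v/I_X(v)$.
\end{lemma}

\begin{proof}
Take $x\in E$ and let $m(r)=|E\cap B_X(x,r)|/v$. For almost every $r$,
\[
P(E\cap B_X(x,r))+P(E\setminus B_X(x,r))\le I_X(v)+2v\,m'(r).
\]
By Theorem~\ref{thm:concave}, the left side is at least $(m^\beta+(1-m)^\beta)I_X(v)$. So the interval where $0<m<1$ has length at most
\[
\frac{2v}{I_X(v)}\int_0^1\frac{dm}{m^\beta+(1-m)^\beta-1},
\]
and the integral is finite because $0<\beta<1$.
\end{proof}

Until Section~\ref{sec:subquadratic} we assume $n\ge3$, and all spaces come from closed convex sets $C\subset\rr^{d+1}$. Two cases will be handled together:
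\begin{align*}
&\text{the \emph{Riemannian case}:} && d=n, && p=2, && X(C)=\ptl C;\\
&\text{the \emph{solid case}:} && d=n-1, && p=1, && X(C)=C.
\end{align*}
In both, $X(C)$ has dimension $n$ and carries its intrinsic distance. We use the notation $X(K)$ also for convex sets $K$ in Euclidean spaces of other dimensions. When $C$ is a half-space we write $\HH=X(C)$. Thus $\HH$ is $\rr^n$ or a half-space of $\rr^n$, and $I_\HH(v)=c_\HH v^\beta$. Its isoperimetric regions are balls in the first case, and half-balls centered on the boundary in the second.

An unbounded closed convex set $C\subset\rr^{d+1}$ will be called \emph{$\delta$-regular} if it is a union of closed balls of radius $\delta$ and $\ptl C$ is connected. In the solid case we allow $\ptl C=\emptyset$. Near each boundary point, in a neighborhood whose size depends only on $\delta$, such a set is the epigraph of a convex $C^{1,1}$ function on the tangent hyperplane, with Hessian bounded in terms of $\delta$. So $X(C)$ is a noncollapsed space. By Blaschke's rolling theorem \cite{bs}, an unbounded closed convex set with smooth boundary and principal curvatures in $(0,1/\delta]$ is $\delta$-regular.

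The following is a uniform version of an estimate of B\'erard and Meyer \cite{bm}.

\begin{lemma}
\label{lem:small}
Let $C$ be $\delta$-regular and $X=X(C)$. Then
\[
\liminf_{v\to0}\frac{I_X(v)}{I_\HH(v)}\ge1,\qquad I_X(v)\ge c\,\min\{v,1\}^\beta\quad\text{for all }v>0,
\]
where $c>0$ depends only on $n$ and $\delta$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. On balls of a radius depending only on $n$, $\delta$, $\eps$, the space $X$ is so close to a subset of $\HH$ in Lipschitz distance that the sharp $L^1$ Sobolev inequality of $\HH$ holds up to a factor $1+\eps$. Take a partition of unity $\{\phi_j\}$ subordinate to such balls, with $\sum_j|\nabla\phi_j|\le\La(n,\delta,\eps)$. Then
\[
c_\HH|E|^\beta\le\sum_j c_\HH\|\phi_j1_E\|_{L^{1/\beta}}\le(1+\eps)\big(P(E)+\La|E|\big).
\]
This gives both claims, since $I_X$ is nondecreasing.
\end{proof}

Convergence of closed convex sets will always mean local Hausdorff convergence. The next lemma plays the role of Proposition~4.2 and Lemma~4.3 in \cite{rv}.

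\begin{lemma}
\label{lem:limit}
Let $C_i\to C$, where all these sets are $\delta$-regular, and let $v>0$.
\begin{enumerate}
\item[(i)] $\limsup_i I_{X(C_i)}(v)\le I_{X(C)}(v)$.
\item[(ii)] If $E_i\subset X(C_i)$ lie in a fixed bounded subset of $\rr^{d+1}$ and $|E_i|\to v$, then $\liminf_iP(E_i)\ge I_{X(C)}(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place the origin in the interior of $C$, and let $g_i$, $g$ be the Minkowski functionals of $C_i$, $C$. They are convex, they are $C^1$ where they are positive, and $g_i\to g$ locally uniformly. Hence $g_i\to g$ in $C^1_{\rm loc}(\{g>0\})$. Let $\chi$ be a smooth function equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. The maps
\[
G_i(x)=\Big(1+\chi(g(x))\Big(\frac{g_i(x)}{g(x)}-1\Big)\Big)\,x
\]
converge to the identity in $C^1_{\rm loc}(\rr^{d+1})$, and $g\circ G_i=g_i$ on $\{g\ge1/2\}$. So on any fixed ball, for large $i$, the map $G_i$ is a diffeomorphism onto its image that identifies $C_i$ with $C$ and $\ptl C_i$ with $\ptl C$. Its bilipschitz constant tends to $1$.

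Now (ii) follows from the continuity of $I_{X(C)}$. For (i), given $\eps>0$, continuity and truncation provide a bounded set $F\subset X(C)$ with $|F|>v$ and $P(F)\le I_{X(C)}(v)+\eps$. We pull it back by $G_i$ and use that $I_{X(C_i)}$ is nondecreasing.
\end{proof}

\section{Cylinders over rounded cones}
\label{sec:cylinders}

In this section we introduce the cylinders that will appear at infinity, and the compact convex sets that will serve as horizontal sections. We first need the second term of the profile at small volumes.

Let $\sigma_p$ be the $p$-th elementary symmetric function, and let $S=\sigma_p(\kappa_1,\dots,\kappa_d)$, where the $\kappa_j$ are the principal curvatures of $\ptl C$. So $S$ is half the scalar curvature in the Riemannian case and the mean curvature in the solid case. For a fixed compact space the following result goes back to Druet \cite{dr} and Fall \cite{fa}. We include a proof because we need it along sequences, with no control on the derivatives of the curvature.

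\begin{lemma}
\label{lem:expansion}
There is a constant $b=b(n,p)>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $C$ is $\delta$-regular and $\ptl C$ is smooth near $x\in\ptl C$, then
\[
I_{X(C)}(v)\le I_\HH(v)\big(1-(bS(x)+o(1))\,v^{p/n}\big)\qquad\text{as }v\to0.
\]
\item[(ii)] Let $C_i$ be $\delta$-regular with smooth boundary, and let $E_i\subset X(C_i)$ be isoperimetric regions of volumes $v_i\to0$. Suppose that $S\le\bar S$ at all points of $\ptl C_i$ within distance $1$ of $E_i$, for some constant $\bar S\ge0$. Then
\[
P(E_i)\ge I_\HH(v_i)\big(1-(b\bar S+o(1))\,v_i^{p/n}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (ii). We may pass to subsequences and assume $P(E_i)\le I_\HH(v_i)$. Then $E_i$ has a point on $\ptl C_i$; in the solid case this follows from the Euclidean isoperimetric inequality. After a rigid motion this point is the origin, and near it $C_i$ is the epigraph of a function $u_i$ with $u_i(0)=0$, $\nabla u_i(0)=0$ and uniformly bounded Hessian.

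Let $\omega$ be the volume of an isoperimetric region of radius $1$ in $\HH$, and define $r_i$ by $v_i=\omega r_i^n$. We may assume that $U_i(x)=r_i^{-2}u_i(r_ix)$ converges in $C^1_{\rm loc}(\rr^d)$. Parametrize $r_i^{-1}X(C_i)$, on larger and larger subsets of $\HH$, by
\[
x\mapsto(x,r_iU_i(x))\qquad\text{or}\qquad (x,t)\mapsto(x,t+r_iU_i(x)),
\]
according to the case. Let $F_i\subset\HH$ correspond to $r_i^{-1}E_i$. By Lemmas~\ref{lem:diam} and \ref{lem:small}, the sets $F_i$ are uniformly bounded. Moreover $|F_i|\to\omega$ and $\limsup P(F_i)\le I_\HH(\omega)$. So a subsequence converges in $L^1$ to a unit ball or half-ball $\Om$, centered at some $x_0\in\rr^d$, and $P(F_i)\to P(\Om)$. By Reshetnyak's theorem \cite[Thm.~2.39]{afp}, integrals of continuous functions of the point and the unit normal $\nu$ over the reduced boundaries converge as well. Write $y=x-x_0$.

In the Riemannian case the parametrization multiplies volume by $(1+r_i^2|\nabla U_i|^2)^{1/2}$ and area by $(1+r_i^2|\nabla^\top U_i|^2)^{1/2}$, where $\top$ denotes the part orthogonal to $\nu$. We have
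\begin{gather*}
2\sigma_2(\nabla^2U)=\divv\big(\Delta U\,\nabla U-\nabla^2U\,\nabla U\big),\\
\divv\big(|\nabla U|^2y-(y\cdot\nabla U)\nabla U\big)=(n-1)|\nabla U|^2-y\cdot\big(\Delta U\,\nabla U-\nabla^2U\,\nabla U\big).
\end{gather*}
Integrating over $\Om$ we get
\[
\int_{\ptl\Om}|\nabla^\top U_i|^2-(n-1)\int_\Om|\nabla U_i|^2=-\int_{|y|<1}(1-|y|^2)\,\sigma_2(\nabla^2U_i)\,dx.
\]

In the solid case the parametrization preserves volume. Writing $\nu=(\nu',\nu_t)$, it multiplies area by $1-r_i\nu_t\,\nu'\cdot\nabla U_i+O(r_i^2)$. The integral of $\nu_t\,\nu'\cdot\nabla U_i$ over the hemisphere is
\[
\int_{|y|<1}y\cdot\nabla U_i\,dx=\frac12\int_{|y|<1}(1-|y|^2)\,\sigma_1(\nabla^2U_i)\,dx.
\]

Since $P(\Om)=n\omega$, in both cases we obtain
\begin{equation}
\label{eq:quotient}
\frac{P(E_i)}{|E_i|^\beta}=\frac{P(F_i)}{|F_i|^\beta}\Big(1-\frac{r_i^p}{2n\omega}\int_{|y|<1}(1-|y|^2)\,\sigma_p(\nabla^2U_i)\,dx+o(r_i^p)\Big).
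\end{equation}
On bounded sets, the eigenvalues of $\nabla^2U_i$ differ by $o(1)$ from the principal curvatures of $\ptl C_i$. As $P(F_i)\ge c_\HH|F_i|^\beta$, claim (ii) follows with
\[
b=\frac{\omega^{-p/n}}{2n\omega}\int_{\{y\in\rr^d:\,|y|<1\}}(1-|y|^2)\,dy.
\]

For (i), use the same parametrizations at $x$, with any $r_i\to0$, and let $F_i$ be the unit ball or half-ball centered at the origin. The computation leading to \eqref{eq:quotient} applies, and the resulting subsets of $X(C)$ take all small volumes.
\end{proof}

Let $B$ be the closed unit ball of $\rr^d$. We fix a compact convex set $L\subset\rr^d$, of revolution about the first axis and with the origin in its interior, such that
\begin{itemize}
\item its support function $h_L$ is smooth on $\rr^d\setminus\{0\}$;
\item it has exactly one boundary point $y_0$ with more than one supporting hyperplane.
\end{itemize}
To obtain $L$, take a smooth even $2\pi$-periodic function $f\ge0$ that vanishes in $[-\pi,\pi]$ exactly on $[-\pi/4,\pi/4]$ and satisfies $\int_0^{2\pi} f(\theta)\cos\theta\,d\theta=0$. An even solution of $h''+h=f$ is periodic, and is the support function of a planar convex set with a single corner. Rotate this set about its axis of symmetry and translate it along the axis.

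The tangent cone $\Gamma$ of $L-y_0$ at the origin is a circular cone. For $t\ge1$ we define
\[
A_t=\diag(t,1,\dots,1),\qquad W_t=(A_t\Gamma+B)\times\rr,\qquad Z_t=X(W_t).
\]
The cylinders $W_t$ are $1$-regular. Let
\[
J(v)=\inf_{t\ge1}I_{Z_t}(v),\qquad S_0=\binom{d-1}{p}.
\]
Note that $S_0>0$ because $n\ge3$, and that $J$ is upper semicontinuous.

\begin{proposition}
\label{prp:J}
The function $J$ has the following properties.
\begin{enumerate}
\item[(i)] $J(v)\le\La(n)\sqrt v$ for all $v>0$.
\item[(ii)] $J(v)\le I_\HH(v)\big(1-(bS_0+o(1))v^{p/n}\big)$ as $v\to0$.
\item[(iii)] $J(v)<I_\HH(v)$ and $J(v)<I_{\ell Z_t}(v)$ for all $v>0$, $t\ge1$ and $\ell>1$.
\end{enumerate}
\end{proposition}

\begin{proof}
When $t\to\infty$, the cones $A_t\Gamma$ converge to a half-line. So $W_t$ converges to a $1$-regular set $W_\infty$, and $X(W_\infty)$ contains the product of a half-plane with $X(B')$, where $B'$ is the unit ball of $\rr^{d-1}$. Products of discs with $X(B')$ have perimeter $\La(n)\sqrt v$. Thus (i) follows from Lemma~\ref{lem:limit}(i).

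The boundary of $W_t$ contains an open subset of $\esf^{d-1}\times\rr$, where $S=S_0$. By Lemma~\ref{lem:expansion}(i), each $I_{Z_t}$ satisfies the bound in (ii).

This bound and Lemma~\ref{lem:small} show that the nonincreasing function $I_{Z_t}(v)/v^\beta$ tends to $c_\HH$ as $v\to0$ and is everywhere smaller than $c_\HH$. If it took the same value at $v_1<v_2$, the concave function $I_{Z_t}^{1/\beta}$ would be linear on $[0,v_2]$, which contradicts these two facts. So it is strictly decreasing, and
\[
I_{\ell Z_t}(v)=\ell^{n-1}I_{Z_t}(\ell^{-n}v)>I_{Z_t}(v)\ge J(v).\qedhere
\]
\end{proof}

We now fix a path of convex sets which starts at a ball and then runs through dilations of every $A_tL$ infinitely often. For $s\ge0$ let $t(s)=1+s\sin^2s$. Choose smooth nonnegative functions $q$, $\mu$, $\la$ on $[0,\infty)$, with $\la\le2$, such that
\begin{itemize}
\item $q(0)=\la(0)=0$ and $\mu(0)=1$;
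\item $\mu>0$ on $[0,1]$ and $\mu=0$ on $[2,\infty)$;
\item for $s\ge1$, $\la(s)=1+1/s$ and $\hh^{n-1}\big(X(q(s)A_{t(s)}L)\big)=1$.
\end{itemize}
The set $L_s=q(s)A_{t(s)}L+\mu(s)B$ has a support function $\eta(s,u)$ that is smooth and positive for $u\ne0$. The measure $\hh^{n-1}(X(L_s))$ lies between two positive constants independent of $s$. For $\rho>0$ let
\begin{equation}
\label{eq:K}
K(\rho,s)=\rho L_s+\la(s)B=\rho\,q(s)A_{t(s)}L+\ell B,\qquad \ell=\rho\mu(s)+\la(s).
\end{equation}

\begin{lemma}
\label{lem:sections}
Let $k\ge1$, $\rho_i\to\infty$, $0\le s_i\le k$ and $w_i\in K(\rho_i,s_i)$. Then the radii $\ell_i$ in \eqref{eq:K} satisfy $\liminf\ell_i\ge1+1/k$. A subsequence of $K(\rho_i,s_i)-w_i$ converges to $\rr^d$, to a half-space, or to a translate of $\ell(A_t\Gamma+B)$ with $t\ge1$ and $\ell>1$.
\end{lemma}

\begin{proof}
The first claim holds because $\mu$ has a positive minimum on $[0,1]$ and $\la\ge1+1/k$ on $[1,k]$. For the second we pass to subsequences freely. We use that a closed convex set containing a half-space is a half-space or $\rr^d$.

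If $\ell_i\to\infty$, the limit contains balls of every radius that contain the origin. Hence it contains a half-space.

Otherwise $\ell_i\to\ell\in(1,\infty)$ and $s_i\to s\ge1$. By \eqref{eq:K}, it suffices to show that, for $y_i\in L$, any limit $L'$ of $\rho_i(L-y_i)$ is a translate of $\Gamma$ or contains a half-space. Let $y_i\to y$. By convexity $L'$ contains the tangent cone of $L-y$ at the origin, which settles the case $y\ne y_0$. If $\rho_i|y_i-y_0|$ is bounded, then $L'$ is a translate of $\Gamma$. In the remaining case $y_i\to y_0$ and $\rho_i|y_i-y_0|\to\infty$. Then $|y_i-y_0|^{-1}(L-y_i)\to\Gamma-y'$ for a unit vector $y'\in\Gamma$. So $L'$ contains the tangent cone of $\Gamma-y'$ at the origin, and this cone contains a half-space.
\end{proof}

\section{Convex sets without isoperimetric regions}
\label{sec:examples}

Points of $\rr^{d+1}$ will be written $(w,z)$, and $z\in\rr$ will be called the height. Fix an exponent $a$ with $1/(n-1)\le a<1$. Constants denoted by $c$ or $\La$ depend only on $n$, $a$ and the choices made in Section~\ref{sec:cylinders}; a subscript indicates further dependence. For $R>0$ let
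\[
\rho_R(z)=R\big((z/R)^{2a}-1\big)^{1/2},\qquad D_R=\{(w,z):z\ge R,\ |w|\le\rho_R(z)\}.
\]
The set $D_1$ is the epigraph of $(1+|w|^2)^{1/(2a)}$, and $D_R=RD_1$. So $\ptl D_R$ is smooth, with principal curvatures in $(0,\La/R]$. From now on $R\ge 1$ is large enough that $\La/R\le4$.

Given smooth functions $\rho>0$ and $s\ge0$ on $(R,\infty)$, we consider the sets $K_z=K(\rho(z),s(z))$. We denote by $\ell(z)$ their radii in \eqref{eq:K} and by
\[
h(z,u)=\rho(z)\,\eta(s(z),u)+\la(s(z))\,|u|
\]
their support functions. With $\nabla$ the gradient in $u\in\rr^d$, we put
\[
\eps(z)=\frac1z+\max_{|u|=1}\big(|\nabla h_z(z,u)|+|h_{zz}(z,u)|\big).
\]
By homogeneity, $|h_z|\le\eps(z)$ when $|u|=1$. We call $(\rho,s)$ \emph{admissible}, with parameters $R$ and $z_0\ge4R$, if the following hold.
\begin{enumerate}
\item[(A1)] $\rho=\rho_R$ and $s=0$ on $(R,2z_0]$. The functions $s$ and $z^{-a}\rho$ are nondecreasing.
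\item[(A2)] For $z\ge z_0$ and $|u|=1$ we have $h_z>0>h_{zz}$, $\rho\eta\ge2$, $\ell\ge1$ and $\eps\le1/2$.
\item[(A3)] $s(z)\to\infty$ and $\eps(z)\to0$ as $z\to\infty$.
\end{enumerate}
To an admissible pair we associate
\[
C=\{(0,R)\}\cup\{(w,z):z>R,\ w\in K_z\},\qquad X=X(C).
\]
The set $C$ agrees with $D_R$ up to height $2z_0$. Its sections increase with $z$ and satisfy
\begin{equation}
\label{eq:inclusions}
\rho L_s\subset K_z\subset2\rho L_s.
\end{equation}

\begin{lemma}
\label{lem:geometry}
The set $C$ is convex and has smooth boundary, with principal curvatures $0<\kappa_1\le\dots\le\kappa_d\le4$. In particular it is $\frac14$-regular. At heights where $\eps<1$,
\begin{equation}
\label{eq:curvatures}
\kappa_1\le\frac{\eps}{(1-\eps)^2},\qquad\kappa_d\le\frac{\max\{\eps,1/\ell\}}{(1-\eps)^2}.
\end{equation}
Moreover, $I_X\le J$.
\end{lemma}

\begin{proof}
The set $C$ is defined by the inequalities $w\cdot u\le h(z,u)$, and $h$ is concave in $z$. So $C$ is convex. By \eqref{eq:K}, the restriction $Q$ of $\nabla^2h$ to $u^\perp$ satisfies $Q\ge\ell>0$ when $|u|=1$. Hence $(u,z)\mapsto(\nabla h(z,u),z)$, for $u\in\esf^{d-1}$, is a smooth regular parametrization of $\ptl C\cap\{z>R\}$. The outer normal is proportional to $(u,-h_z)$. Tangent vectors have the form
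\[
Y=(Q\xi+\tau\nabla h_z,\tau),\qquad\xi\in u^\perp,\ \tau\in\rr,
\]
and the second fundamental form is
\[
\mathrm{II}(Y,Y)=\frac{Q\xi\cdot\xi-h_{zz}\tau^2}{(1+h_z^2)^{1/2}}.
\]
It is positive definite and at most $|Q\xi|^2/\ell+\eps\tau^2$, while $|Y|^2\ge(1-\eps)^2(|Q\xi|^2+\tau^2)$. This proves \eqref{eq:curvatures}. Together with (A1) and (A2), it gives $\kappa_d\le4$.

Fix $t\ge1$. By (A3) there are heights $z_i\to\infty$ with $s(z_i)\ge2$ and $t(s(z_i))=t$. The number $q=q(s(z_i))$ does not depend on $i$, while $\rho(z_i)\to\infty$ and $\la(s(z_i))\to1$. So $K_{z_i}-w_i\to A_t\Gamma+B$, where $w_i=\rho(z_i)\,qA_ty_0$. Since $h_z\to0$, we get $C-(w_i,z_i)\to W_t$. Lemma~\ref{lem:limit}(i) gives $I_X\le I_{Z_t}$.
\end{proof}

The next estimate follows the slicing argument of \cite{ds} and \cite[Thms.~3.9 and 4.1]{rv}, which separates the sections of a set into large and small ones. It is essential that the coefficient of $P(E)^2$ does not depend on $k$.

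\begin{lemma}
\label{lem:slicing}
If $E\subset X\cap\{z\le T\}$ has finite perimeter and $s(T)\le k$, then
\begin{equation}
\label{eq:slicing}
|E|\le\La R^n+\La R^{2-n}P(E)^2+\La_kP(E)^{1/\beta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $E_z\subset X(K_z)$ be the section of $E$ at height $z$, and put
\[
m(z)=\hh^{n-1}(E_z),\qquad A(z)=\hh^{n-1}(X(K_z)).
\]
The function $A$ is continuous and nondecreasing. From \eqref{eq:inclusions}, (A1) and $a(n-1)\ge1$,
\begin{equation}
\label{eq:area}
A(z)\ge c\rho(z)^{n-1}\ge cR^{n-2}z\qquad\text{for }z\ge2R.
\end{equation}
For these heights, concavity gives $0<h_z\le\rho_1'(2)$ when $|u|=1$. So the volume element of $X$ lies between $d\hh^{n-1}dz$ and $\La\,d\hh^{n-1}dz$.

We claim that $m(\zeta)\le P(E)$ for almost every $\zeta$. In the solid case this follows by vertical projection, since $K_\zeta\times[\zeta,\infty)\subset C$ and $E$ is bounded. In the Riemannian case, the height is a convex function on $X$ because the outer normal points downward. Hence the unit vector field in the direction of its gradient has nonnegative divergence. The claim follows from the divergence theorem on $E\cap\{z>\zeta\}$.

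Let $z_*$ be the essential supremum of the heights $z\ge2R$ with $m(z)>A(z)/2$, and let $z_*=2R$ if these form a null set. The part of $X$ below height $2R$ has volume $\La R^n$. If $z_*>2R$, the claim gives $A(z_*)\le2P(E)$. Then, by \eqref{eq:area}, the part of $X$ between the heights $2R$ and $z_*$ has volume at most
\[
\La z_*A(z_*)\le\La R^{2-n}A(z_*)^2\le\La R^{2-n}P(E)^2.
\]

For $z\le T$, \eqref{eq:inclusions} gives $c_kB\subset\rho^{-1}K_z\subset\La_kB$. So $X(\rho^{-1}K_z)$ is $\La_k$-bilipschitz to $X(B)$. Let $P_z$ be the perimeter of $E_z$ in $X(K_z)$. For almost every $z\in(z_*,T)$, the isoperimetric inequality of the sphere or the ball yields $m(z)^{(n-2)/(n-1)}\le\La_kP_z$. Therefore
\[
m(z)\le\La_kP(E)^{1/(n-1)}P_z.
\]
By the coarea formula $\int P_z\,dz\le P(E)$. So the volume of $E$ above $z_*$ is at most $\La_kP(E)^{1/\beta}$.
\end{proof}

We can now show that no minimizer exists when the sections change slowly enough.

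\begin{proposition}
\label{prp:slow}
There are $R\ge1$ and a decreasing sequence $\eps_k\to0$ in $(0,1/2]$ with the following property. Let $(\rho,s)$ be admissible with parameters $R$ and $z_0$. Suppose that there are heights $z_0<z_1<z_2<\cdots$, tending to infinity, such that for every $k\ge1$
\begin{equation}
\label{eq:slow}
s\le k\ \text{ on }(R,2z_k],\qquad\eps\le\eps_k\ \text{ on }[z_{k-1}/2,\infty).
\end{equation}
Then $X$ has no isoperimetric region.
\end{proposition}

\begin{proof}
An isoperimetric region $E$ is bounded by Lemma~\ref{lem:diam}. Let $T$ be its greatest height and $v$ its volume. Either $T\le z_0$, or $z_{k-1}<T\le z_k$ for some $k$. So it is enough to prove the next two statements for all admissible pairs.
\begin{enumerate}
\item[(a)] If $R$ is large enough, no isoperimetric region has $T\le z_0$.
\item[(b)] For each large $R$ and each $k\ge1$, there is $\eps_k>0$ such that no isoperimetric region satisfies $T>z_0$, $s(2T)\le k$, and $\eps\le\eps_k$ on $[T/2,\infty)$.
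\end{enumerate}

We first bound $v$. By Lemma~\ref{lem:geometry} and Proposition~\ref{prp:J}(i),
\begin{equation}
\label{eq:upper}
P(E)\le J(v)\le\La\sqrt v.
\end{equation}
If $R$ is large, independently of $k$, the middle term in \eqref{eq:slicing} is therefore at most $v/2$. In the situation of (b) we get $v\le\La R^n+\La_kv^{1/(2\beta)}$. As $2\beta>1$, this bounds $v$ in terms of $R$ and $k$.

In the situation of (a), $F=R^{-1}E$ is a subset of $X(D_1)$, and \eqref{eq:slicing} gives $|F|\le\La(1+P(F)^2)$. Lemma~\ref{lem:small} gives $P(F)\ge c\min\{|F|,1\}^\beta$. Together they imply $|F|\le\La(P(F)^2+P(F)^{1/\beta})$, that is,
\[
v\le\La R^{2-n}P(E)^2+\La P(E)^{1/\beta}.
\]
By \eqref{eq:upper}, for large $R$ this bounds $v$ independently of $R$.

Suppose now that (a) or (b) fails. Then there are sets $C_i$, given by admissible pairs, and isoperimetric regions $E_i\subset X(C_i)$ of bounded volumes $v_i$, with highest points $x_i=(w_i,T_i)$. By Lemmas~\ref{lem:diam} and \ref{lem:small}, their diameters are bounded. We pass to a subsequence such that $C_i-x_i$ converges to some $C_\infty$ and $v_i\to v\ge0$.

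If (a) fails, we can take $R_i\to\infty$. Then $C_i$ agrees with the $cR_i$-regular set $D_{R_i}$ on the ball of radius $R_i$ about $x_i$. So $C_\infty$ is a half-space or $\rr^{d+1}$, and $S\to0$ uniformly within distance $1$ of $E_i$.

If (b) fails, then $R$ and $k$ are fixed, and the supremum of $\eps$ on $[T_i/2,\infty)$ tends to $0$. In particular $T_i\to\infty$, and by (A1) the infimum of $\rho$ on that interval tends to infinity. Since $h_z\to0$ there, $C_\infty$ is the vertical cylinder over one of the limits in Lemma~\ref{lem:sections}. That lemma and \eqref{eq:curvatures} also give $S\le(1+1/k)^{-p}S_0+o(1)$ within distance $1$ of $E_i$.

In either situation we have obtained two facts. First, $C_\infty$ is $\rr^{d+1}$, a half-space, or a translate of $\ell W_t$ with $\ell>1$, and the first option occurs only in the solid case. Second, there is a constant $0\le\bar S<S_0$ such that, for large $i$, $S\le\bar S$ within distance $1$ of $E_i$.

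\smallskip
\noindent\emph{Case 1: $v>0$.} Lemma~\ref{lem:limit}(ii) and \eqref{eq:upper} give
\[
I_{X(C_\infty)}(v)\le\liminf_{i\to\infty}P(E_i)\le\limsup_{i\to\infty}J(v_i)\le J(v).
\]
This contradicts Proposition~\ref{prp:J}(iii), since also $I_{\rr^n}\ge I_\HH$.

\smallskip
\noindent\emph{Case 2: $v=0$.} Lemma~\ref{lem:expansion}(ii), \eqref{eq:upper} and Proposition~\ref{prp:J}(ii) give
\[
1-(b\bar S+o(1))\,v_i^{p/n}\le\frac{P(E_i)}{I_\HH(v_i)}\le1-(bS_0+o(1))\,v_i^{p/n}.
\]
This contradicts $\bar S<S_0$.
\end{proof}

It remains to find pairs to which Proposition~\ref{prp:slow} applies.

\begin{theorem}
\label{thm:main}
Let $n\ge3$ and $2\le\alpha<n$. There is a noncollapsed space $X$ of each of the following types that has no isoperimetric region of any volume:
\begin{enumerate}
\item[(i)] a complete noncompact smooth $n$-manifold with sectional curvatures in $(0,16]$, which is a convex hypersurface of $\rr^{n+1}$;
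\item[(ii)] an unbounded convex body in $\rr^n$ with smooth boundary and principal curvatures in $(0,4]$.
\end{enumerate}
For a point $o\in X$, the ratio $|B_X(o,r)|/r^\alpha$ stays between two positive constants for $r\ge1$. Alternatively, given any function $V$ with $V(r)/r^n\to0$ as $r\to\infty$, we can require $|B_X(o,r)|\ge V(r)$ for all large $r$.
\end{theorem}

\begin{proof}
Let $a=(\alpha-1)/(n-1)$, and take $R$ and $\eps_k$ from Proposition~\ref{prp:slow}. We set $\rho=\rho_R$ and $s=0$ up to height $2z_0$. For $z\ge z_0/2$ we regard $\gamma=z\rho'/\rho$ as a function of $y=\log z$, and we require
\begin{equation}
\label{eq:gamma}
a\le\gamma<1,\qquad\Big|\frac{d\gamma}{dy}\Big|\le\frac{\gamma(1-\gamma)}2.
\end{equation}
The function $\rho_R$ satisfies \eqref{eq:gamma} for large $z$, with $\gamma\to a$. Under \eqref{eq:gamma}, $z^{-a}\rho$ is nondecreasing, $z/\rho$ is increasing, and
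\[
-\frac{z^2\rho''}{\rho}=\gamma(1-\gamma)-\frac{d\gamma}{dy}\in\Big[\frac{\gamma(1-\gamma)}2,\,1\Big].
\]

Let $\chi$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For numbers $\tau_k\ge1$ and heights $z_k\ge4e^{\tau_k}z_{k-1}$ to be chosen, define
\[
s(z)=\sum_{k\ge1}\chi\Big(\frac1{\tau_k}\log\frac z{2z_{k-1}}\Big).
\]
Thus $s$ rises from $k-1$ to $k$ on the \emph{transition interval} $[2z_{k-1},2e^{\tau_k}z_{k-1}]$, and $s\le k$ up to height $2z_k$. On the transition intervals we also require $\gamma\le(1+a)/2$. If $\rho\ge1$, then on the $k$-th one we have, for $|u|=1$,
\[
\frac{zh_z}{\rho}=\gamma\eta+O(1/\tau_k),\qquad\frac{z^2h_{zz}}{\rho}=\frac{z^2\rho''}{\rho}\,\eta+O(1/\tau_k).
\]
The implied constants depend only on $k$, and $\eta\ge c_k$. So we can fix $\tau_k$, depending only on $k$, such that $h_z>0>h_{zz}$ there. Where $s$ is constant these inequalities are clear.

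On $[z_{k-1}/2,2z_k]$ we likewise have $\eps\le\La_k\rho/z$ and $\eta\ge c_k$. Also $\ell\ge1$ once $\rho$ is large. Since $\rho$ and $z/\rho$ increase, there are constants $M_k$, independent of the choice of $\rho$ and of the heights, such that admissibility and \eqref{eq:slow} follow from
\begin{equation}
\label{eq:Mk}
\rho\ge M_k\quad\text{and}\quad z/\rho\ge M_k\qquad\text{at }z=z_{k-1}/2,\quad k\ge1.
\end{equation}
When this holds, $X$ has no isoperimetric region by Proposition~\ref{prp:slow}. By Lemma~\ref{lem:geometry} and the Gauss equation, it is noncollapsed and has the stated curvature bounds.

Let us compute its volume growth. Take $o=(0,R)$. The boundary curves $z\mapsto(\nabla h(z,u),z)$ have speed at most $2$ above height $z_0$. So for large $z$, the points of $X$ at height $z$ are at distance comparable to $z$ from $o$. By \eqref{eq:inclusions}, the sections have measure comparable to $\rho^{n-1}$. Since $\rho(z)\le\rho(2z)\le2\rho(z)$ for large $z$, we conclude that
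\begin{equation}
\label{eq:growth}
|B_X(o,r)|\ \text{ is comparable to }\ r\rho(r)^{n-1}\ \text{ for large }r.
\end{equation}

To get growth $r^\alpha$, take $\rho=\rho_R$ everywhere, and choose $z_0,z_1,\dots$ successively large enough for all the requirements above.

For the last assertion, by \eqref{eq:growth} it suffices to achieve $\rho(z)/z\ge\varphi(z)$ for large $z$, where $\varphi$ is a given function decreasing to $0$. After the first transition interval we lower $\gamma$ to $a$, respecting \eqref{eq:gamma}. From then on we keep $\gamma=a$, except on one \emph{waiting interval} placed after each transition interval. There $\gamma$ first increases and then returns to $a$, following $d\gamma/dy=\pm\gamma(1-\gamma)/4$, with the corners smoothed on intervals of length at most $1$. However long the waiting interval is, over it
\[
\int(1-\gamma)\,dy\le 8\log(1/a)+\La.
\]
So $\rho/z$ decreases there by at most a fixed factor.

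Suppose $\rho$ has been defined up to the start of the $k$-th waiting interval. We first fix the length, in the variable $y$, of the stretch from the end of that interval to $z_k/2$, so large that \eqref{eq:Mk} holds for $k+1$. This can be done before choosing the length of the waiting interval, because waiting only increases $\rho$ and $z/\rho$. We then know a constant $\delta_k>0$, independent of the lengths of the $k$-th and $(k+1)$-th waiting intervals, such that $\rho/z\ge\delta_k$ until the end of the latter. Finally we make the $k$-th waiting interval so long that $\varphi\le\delta_k$ at its end. By induction, $\rho/z\ge\varphi$ beyond the first waiting interval.
\end{proof}

\section{Spaces of subquadratic volume growth}
\label{sec:subquadratic}

We now show that the exponent $2$ in Theorem~\ref{thm:main} cannot be lowered. Here $X$ is any noncollapsed space of dimension $n\ge2$. A \emph{limit at infinity} of $X$ is a pointed Gromov--Hausdorff limit of $(X,x_i)$ along a diverging sequence $x_i$. It is again a space, with the same lower bound on the volume of unit balls. We use three known facts.
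\begin{enumerate}
\item[(F1)] Every limit at infinity $X_\infty$ satisfies $I_X\le I_{X_\infty}$. If $X$ has no isoperimetric region of volume $v$, then $I_X(v)=I_{X_\infty}(v)$ for some limit at infinity \cite{anp,apps2}.
\item[(F2)] Every limit at infinity is isometric to a product $Y\times\rr$; see \cite{abfp,ap}.
\item[(F3)] If $I_X$ is bounded, then $X$ has isoperimetric regions of all sufficiently large volumes \cite{ap}.
\end{enumerate}

\begin{theorem}
\label{thm:subquadratic}
Let $X$ be a noncollapsed space such that $|B_X(o,r)|/r^2\to0$ as $r\to\infty$. Then $X$ has isoperimetric regions of all sufficiently large volumes.
\end{theorem}

\begin{proof}
If some limit at infinity $Y\times\rr$ has $Y$ compact, comparison with slabs and (F1) give $I_X\le2\hh^{n-1}(Y)$, and (F3) applies. So assume that $Y$ is noncompact for every limit at infinity $X_\infty=Y\times\rr$. Constants below depend only on $n$ and on the lower bound for the volume of unit balls.

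A ray starts at every point of $Y$. So every $x\in X_\infty$ lies in an isometrically embedded flat half-plane. Counting disjoint unit balls centered on this half-plane, we get
\[
|B_{X_\infty}(x,r)|\ge cr^2\qquad\text{for }r\ge1.
\]
We turn this into an isoperimetric inequality as in Coulhon and Saloff-Coste \cite{cs}. Let $E\subset X_\infty$ have volume $v\ge1$, and take $r=\La\sqrt v$ so that all balls of radius $r$ have volume at least $2v$. The scale-invariant $(1,1)$-Poincar\'e inequality of nonnegatively curved spaces \cite{ra} gives
\[
|E\cap B_{X_\infty}(x,r)|\le\La r\,P\big(E,B_{X_\infty}(x,2r)\big).
\]
We sum over a maximal $r$-separated set of points $x$. The balls of radius $2r$ have bounded overlap by the Bishop--Gromov inequality, so $v\le\La rP(E)$. Hence
\[
I_{X_\infty}(v)\ge c\sqrt v\qquad\text{for }v\ge1.
\]

On the other hand, if $v=|B_X(o,r)|$, the Bishop--Gromov inequality gives $I_X(v)\le nv/r$. By hypothesis this is $o(\sqrt v)$. So for all large $v$ we have $I_X(v)<I_{X_\infty}(v)$ for every limit at infinity, and (F1) provides an isoperimetric region.
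\end{proof}

\begin{corollary}
\label{cor:exponents}
Let $n\ge2$ and $1\le\alpha\le n$. The following are equivalent.
\begin{enumerate}
\item[(i)] Every complete noncollapsed $n$-manifold of nonnegative sectional curvature, with volume growth comparable to $r^\alpha$, has isoperimetric regions of all large volumes.
\item[(ii)] Every such manifold has at least one isoperimetric region.
\item[(iii)] Either $\alpha<2$ or $\alpha=n$.
\end{enumerate}
The same equivalence holds for noncollapsed unbounded convex bodies in $\rr^n$.
\end{corollary}

\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) by Theorem~\ref{thm:main}. If $\alpha<2$, then (i) is Theorem~\ref{thm:subquadratic}. If $\alpha=n$, it is the existence theorem for Euclidean volume growth, proved in \cite{abfp} for manifolds and in \cite{lrv} for convex bodies.
\end{proof}

\end{document}
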